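\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[proposition]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathsf G}
\newcommand{\K}{\mathsf K}
\newcommand{\U}{\mathsf U}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\Sym}{\operatorname{Sym}}
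\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\srk}{\operatorname{srk}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\T}{\mathsf T}
\newcommand{\dd}{\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Geodesic simplices and Dupont's conjecture]{Geodesic simplices, pointed cones and Dupont's boundedness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Dupont's conjecture: the integrals of an invariant differential form over the geodesic simplices of a symmetric space of noncompact type are uniformly bounded. Every real continuous cohomology class of a connected semisimple Lie group with finite centre is therefore bounded. We also find the exact dimensions in which geodesic simplices have bounded volume. The proofs use a compact space of \emph{pointed cones}, in which flat directions are the only source of degeneracy. From the same point of view we characterise the convex projective domains whose simplices have bounded volume, and the closed convex projective manifolds with positive simplicial volume.
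\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the size of geodesic simplices in symmetric spaces of higher rank.

Let $\G$ be a connected semisimple Lie group with finite centre, $\K$ a maximal compact subgroup and $X=\G/\K$ the associated symmetric space, with base point $o$. Two points of $X$ are joined by a unique geodesic. Hence any points $x_0,\ldots,x_m$ span a \emph{geodesic simplex} $\sigma[x_0,\ldots,x_m]$, defined inductively as the geodesic cone from $x_0$ over $\sigma[x_1,\ldots,x_m]$. A $\G$-invariant $m$-form $\omega$ on $X$ is closed, and
\[
c_\omega(g_0,\ldots,g_m):=\int_{\sigma[g_0o,\ldots,g_mo]}\omega
\]
is a continuous invariant cocycle. Dupont \cite{Du76} showed that $\omega\mapsto[c_\omega]$ is the van Est isomorphism from invariant forms to the continuous cohomology $H^*_c(\G,\R)$. In \cite{Du79} he proved that $c_\omega$ is bounded in degree two, and conjectured that it is always bounded.

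In rank one this holds because geodesic simplices of dimension at least two have bounded volume \cite{IY}. In higher rank there are flats, and simplices may be arbitrarily large. Our main result is the conjecture in full, with the absolute value inside the integral.

\begin{theo}\label{theo:Dupont}{\sc[Dupont's conjecture]}
For every $\G$-invariant $m$-form $\omega$ on $X$ there is a constant $C$ such that every geodesic $m$-simplex $\sigma$ satisfies
\[
\int\vert\sigma^*\omega\vert\leq C\ .
\]
\end{theo}

The following consequence is the weak form of the conjecture. It is the surjectivity half of Problem~A in Monod's list \cite{Monod}.

\begin{theo}\label{theo:Comparison}{\sc[Bounded cohomology]}
The comparison map $H^m_{cb}(\G,\R)\to H^m_c(\G,\R)$ from continuous bounded cohomology is surjective for every $m$. In particular, all Borel classes of $\SL(n,\C)$ are bounded.
\end{theo}

Thus each class $\alpha$ in $H^m_c(\G,\R)$ obeys a Milnor--Wood inequality $\vert\langle\rho^*\alpha,[M]\rangle\vert\leq C_\alpha\Vert M\Vert$, where $M$ is a closed oriented $m$-manifold, $\Vert M\Vert$ is its simplicial volume, and $\rho$ is any representation of $\pi_1(M)$ in $\G$.

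Besides degree two and rank one, the cases of Theorem \ref{theo:Comparison} known to us are the following. Primary characteristic classes are bounded by Gromov \cite{Gromov} and Bucher \cite{Bu1}, and Hartnick and Ott \cite{HO} deduced surjectivity for a class of groups containing the Hermitian ones. The top degree is due to Lafont and Schmidt \cite{LS}, and to Bucher \cite{Bu2} for $\SL(3,\R)$. Other large degrees were treated by Lafont and Wang \cite{LW}, Wang \cite{Wang}, and Kim and Kim \cite{KK}. For the Borel class of degree three, see Bucher, Burger and Iozzi \cite{BBI}. These works use cocycles other than $c_\omega$, for instance those given by barycentric simplices.

Our method also controls volumes. The \emph{splitting rank} $\srk(X)$, studied in \cite{Wang}, is the largest dimension of a totally geodesic submanifold of $X$ which is a Riemannian product $\R\times Y$. It is smaller than the dimension of $X$.

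\begin{theo}\label{theo:Volume}{\sc[Volume of geodesic simplices]}
Let $m\geq1$. The $m$-dimensional volumes of the geodesic $m$-simplices of $X$ are uniformly bounded if and only if $m>\srk(X)$. In particular, geodesic simplices of top dimension have uniformly bounded volume.
\end{theo}

Our approach has a parallel in the work of Labourie and Toulisse \cite{LT} on maximal surfaces in pseudo-hyperbolic spaces. They map a surface into the compact space of all \emph{pointed} surfaces modulo the group. In that space the curvature vanishes only at the point which represents the flat orbits of a diagonal subgroup, and a surface is uniformly hyperbolic exactly when its image stays away from this point.

We work with polyhedral cones of positive matrices. Modulo the linear group, pointed cones form a Grassmannian. Each cone maps to this compact space, and the directions collapsed by the map are those of the diagonalisable groups preserving the cone. We show that the curvature of the symmetric space along the cone is bounded by the square of the differential of this map, and that all invariant forms are bounded by the curvature. Finally, and this is what gives access to Dupont's own cocycles, a geodesic simplex is covered by a bounded number of such cones.

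Several ingredients have a history. Linear simplices of positive matrices were used by Savage \cite{Savage} for the volume form, and by Hamida \cite{Hamida} and Brown \cite{Brown} for the Borel forms. Gelfand and MacPherson \cite{GM} integrated characteristic forms over torus orbits in Grassmannians, and Goncharov \cite{Goncharov} expressed Borel classes by functions of configurations of vectors. Bounds coming from real algebraic geometry already appear in \cite{Gromov,Bu1}.

The idea of \cite{LT} applies to convex cones which are not symmetric. Let $\Omega$ be a properly convex open subset of the real projective space of dimension $d$. We say that $\Omega$ is \emph{decomposable} if the cone over it is a product of two convex cones of positive dimension. A \emph{limit} of $\Omega$ is a properly convex open set in the closure of its orbit under the projective group.

\begin{theo}\label{theo:Hilbert}{\sc[Convex domains]}
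The Hilbert volumes of the projective $d$-simplices contained in $\Omega$ are uniformly bounded if and only if no limit of $\Omega$ is decomposable.
\end{theo}

For $d=2$ both conditions are equivalent to Gromov hyperbolicity, by Colbois, Vernicos and Verovic \cite{CVV} and Benoist \cite{Be03}. For domains with a compact quotient we deduce

\begin{theo}\label{theo:SV}{\sc[Simplicial volume]}
A closed properly convex projective manifold $\Gamma\backslash\Omega$ has positive simplicial volume if and only if $\Omega$ is not decomposable.
\end{theo}

Positivity was known when $\Omega$ is strictly convex, since $\Gamma$ is then hyperbolic \cite{Be04}, and when $\Omega$ is symmetric and not decomposable \cite{LS,Bu2}. We make no claim about the injectivity of the comparison map, and our constants are not explicit.

\subsection{Description of the paper}
\begin{enumerate}
\item Section \ref{s:Cones} places $X$ in the cone of positive matrices and covers geodesic simplices by \emph{simplicial cones}.
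\item Section \ref{s:Pointed} introduces the \emph{space of pointed cones}. From it we build, on each geodesic simplex, a metric of bounded volume which dominates the curvature.
\item Section \ref{s:Curvature} bounds invariant forms and volume elements in terms of the curvature.
\item Section \ref{s:Proofs} combines these results to prove Theorems \ref{theo:Dupont}, \ref{theo:Comparison} and \ref{theo:Volume}.
\item Section \ref{s:Convex}, which can be read independently, proves Theorems \ref{theo:Hilbert} and \ref{theo:SV}.
\item The appendix extracts from classical results the generators of the algebra of invariant forms that we use.
\end{enumerate}

\section{Positive matrices and simplicial cones}\label{s:Cones}

This section compares two notions of convexity for positive matrices, the geodesic one and the linear one. The outcome is the Covering Theorem \ref{theo:Cover}.

We denote by $\Sym_n$ the space of real symmetric $n\times n$ matrices, $n\geq2$, and by $\Pos_n$ the open cone of positive definite ones. Matrices carry the Hilbert--Schmidt norm.

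\subsection{Symmetric spaces and geodesic simplices}\label{ss:Setup}

The group $\GL(n,\R)$ acts on $\Pos_n$ by $g\cdot x=gxg^{t}$. The geodesic from $x$ to $y$ is
\[
x\,\#_u\,y:=x^{1/2}\big(x^{-1/2}yx^{-1/2}\big)^u x^{1/2}\ ,\qquad 0\leq u\leq1\ .
\]
For a tangent vector $Y$ in $\T_x\Pos_n=\Sym_n$, we set
\[
\theta(Y):=x^{-1/2}\,Y\,x^{-1/2}\ .
\]

We assume that $X$ is not a point. The group $\G$ acts on $X$ through the adjoint group of the product of its noncompact factors, so we may replace it by that group. Let $\g=\kk\oplus\p$ be the Cartan decomposition. In a suitable basis, the adjoint representation realises $\g$ as an algebra of real $n\times n$ matrices, with $\kk$ antisymmetric and $\p$ symmetric. Then $X$ is the orbit $\G\cdot\Id=\exp(\p)$ in $\Pos_n$, and the geodesics of $X$ are geodesics of $\Pos_n$.

For $x$ in $X$ the matrix $x^{1/2}$ belongs to $\G$. Therefore $\theta$ maps $\T_xX$ onto $\p=\T_oX$, and carries the value at $x$ of any invariant tensor to its value at $o$. Invariant forms are in this way identified with $\kk$-invariant alternating forms on $\p$. Up to normalisation, the curvature of $X$ on a pair of vectors $Y,Y'$ is the commutator $[\theta(Y),\theta(Y')]$.

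\begin{definition}{\sc[Geodesic simplex]}
Given $x_0,\ldots,x_m$ in $\Pos_n$, the \emph{geodesic simplex} $\sigma[x_0,\ldots,x_m]$ is the smooth map from $[0,1]^m$ to $\Pos_n$ defined by $\sigma[x_0]=x_0$ and
\[
\sigma[x_0,\ldots,x_m](u_1,\ldots,u_m)=x_0\,\#_{u_1}\,\sigma[x_1,\ldots,x_m](u_2,\ldots,u_m)\ .
\]
\end{definition}

This is the usual geodesic simplex composed with the collapse of the cube onto the standard simplex. The collapse is a diffeomorphism between the interiors, so it does not affect our integrals.

\subsection{Polyhedral cones}

Let $v=(v_1,\ldots,v_N)$ be a family of vectors of $\R^n$, in which zero and repeated vectors are allowed. It defines the closed convex cone
\[
\Cone(v):=\Big\{\sum_{i=1}^N t_i\,v_iv_i^{t}\ \Big|\ t_i\geq0\Big\}\subset\Sym_n\ .
\]

\begin{definition}{\sc[Simplicial cone]}
A \emph{simplicial cone} is a set
\[
S=\Big\{\sum_{i=1}^N t_i\,v_iv_i^{t}\ \Big|\ t_i>0\Big\}\ ,
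\]
where the vectors $v_i$ span $\R^n$ and the matrices $v_iv_i^t$ are linearly independent.
\end{definition}

A simplicial cone is contained in $\Pos_n$ and is open in its linear span. Its number of generators $N$ is at most $n(n+1)/2$.

\begin{theorem}\label{theo:Cover}{\sc[Covering Theorem]}
There is an integer $N_0$, depending only on $n$ and $m$, such that the image of every geodesic $m$-simplex of $\Pos_n$ is contained in a union of at most $N_0$ simplicial cones.
\end{theorem}

\subsubsection{Inverses and geodesics}

The \emph{dual family} $v^\vee$ consists of the vectors $w_I$, indexed by the subsets $I=\{i_1<\cdots<i_{n-1}\}$ of $\{1,\ldots,N\}$, such that
\[
\langle w_I,z\rangle=\det(v_{i_1},\ldots,v_{i_{n-1}},z)\qquad\hbox{for all $z$ in $\R^n$.}
\]
Its cardinality depends only on $N$ and $n$.

\begin{lemma}\label{lem:Inverse}
If $x$ belongs to $\Cone(v)\cap\Pos_n$, then $x^{-1}$ belongs to $\Cone(v^\vee)$.
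\end{lemma}

\begin{proof}
Write $x=\sum t_iv_iv_i^t$ and let $z$ be in $\R^n$. We compute the coefficient of $\varepsilon$ in $\det(x+\varepsilon zz^t)$, first directly and then by the Cauchy--Binet formula. This gives
\[
\det(x)\,z^tx^{-1}z=\sum_I\Big(\prod_{i\in I}t_i\Big)\langle w_I,z\rangle^2\ .
\]
Since $z$ is arbitrary, $\det(x)\,x^{-1}=\sum_I(\prod_{i\in I}t_i)\,w_Iw_I^t$.
\end{proof}

\begin{lemma}\label{lem:Geodesic}
If $x$ and $y$ belong to $\Cone(v)\cap\Pos_n$, then the geodesic segment from $x$ to $y$ is contained in $\Cone(v^{\vee\vee})$.
\end{lemma}

\begin{proof}
For $0<u<1$ and $r>0$ we have
\[
r^u=\frac{\sin\pi u}{\pi}\int_0^\infty(1+\lambda r^{-1})^{-1}\lambda^{u-1}\,\dd\lambda\ .
\]
Applied to the eigenvalues of $x^{-1/2}yx^{-1/2}$, this yields the classical expression of a geometric mean through harmonic means \cite{KA}:
\begin{equation}\label{eq:Mean}
x\,\#_u\,y=\frac{\sin\pi u}{\pi}\int_0^\infty\big(x^{-1}+\lambda y^{-1}\big)^{-1}\lambda^{u-1}\,\dd\lambda\ .
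\end{equation}
By Lemma \ref{lem:Inverse}, $x^{-1}+\lambda y^{-1}$ lies in $\Cone(v^\vee)\cap\Pos_n$. By the same lemma, its inverse lies in $\Cone(v^{\vee\vee})$. This cone is closed and convex, so it contains the integral \eqref{eq:Mean}, and also the limits $x$ and $y$.
\end{proof}

\subsubsection{Proof of the Covering Theorem}

Each vertex $x_i$ is a sum of $n$ positive semidefinite matrices of rank one. So there is a family $v^0$ of $n(m+1)$ vectors such that $\Cone(v^0)$ contains all the vertices. Put $v^{j+1}:=(v^j)^{\vee\vee}$. By Lemma \ref{lem:Geodesic} and induction on $j$, the cone $\Cone(v^j)$ contains all the vertices, as well as the image of $\sigma[x_{m-j},\ldots,x_m]$. The whole simplex therefore lies in $\Cone(v^m)\cap\Pos_n$, and the cardinality $N$ of $v^m$ depends only on $n$ and $m$.

By Carath\'eodory's theorem, a point of $\Cone(v^m)\cap\Pos_n$ is a combination, with positive coefficients, of linearly independent generators. Since the point is positive definite, the corresponding vectors span $\R^n$. Hence $N_0=2^N$ is suitable.\qed

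\section{The space of pointed cones}\label{s:Pointed}

We now map simplicial cones to a compact space and pull back its metric. The aim is the following statement, which is all that later sections use.

\begin{theorem}\label{theo:Dom}{\sc[Dominating metric]}
There is a constant $C_0$, depending only on $n$ and $m$, with the following property. For every geodesic $m$-simplex $\sigma$ of $\Pos_n$, there is a measurable field $h$ of positive semidefinite quadratic forms on $(0,1)^m$ such that
\begin{enumerate}
\item at almost every point, for all $a$ and $b$ in $\R^m$,
\begin{equation}\label{eq:Dom}
\big\Vert[\theta(\dd\sigma(a)),\theta(\dd\sigma(b))]\big\Vert\leq 8\,\vert a\vert_h\,\vert b\vert_h\ ,
\end{equation}
\item the volume $\int\sqrt{\det h}\;\dd u$ is at most $C_0$.
\end{enumerate}
\end{theorem}

\subsection{The map to the Grassmannian}

Let $S$ be a simplicial cone with generators $v_1,\ldots,v_N$, and let $x=\sum t_iv_iv_i^t$ be a point of $S$. The \emph{pointed cone} $(x,S)$ is encoded by the $n\times N$ matrix $V$ whose columns are the vectors $\sqrt{t_i}\,v_i$: these columns generate $S$, and $x=VV^t$.

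The group $\GL(n,\R)$ acts on such matrices by left multiplication, and two matrices of rank $n$ are in the same orbit exactly when they have the same row space. The quotient of the set of all matrices of rank $n$ is thus the compact Grassmannian $\Gr(n,N)$, which we regard as the \emph{space of pointed cones}. We identify it with the set of orthogonal projections of rank $n$ in $\Sym_N$. The cone $S$ maps smoothly to it by
\[
\Pi_S(x):=V^tx^{-1}V=\Big(\sqrt{t_it_j}\;v_i^t\,x^{-1}v_j\Big)_{1\leq i,j\leq N}\ .
\]
All the entries of this matrix lie in $[-1,1]$.

\subsection{A Gauss equation}

\begin{proposition}\label{pro:Gauss}{\sc[Gauss equation]}
Let $Y$ and $Y'$ be tangent to $S$ at $x$, and let $J:=V^tx^{-1/2}$. Then
\[
[\theta(Y),\theta(Y')]=-4\,J^t\,[\dd\Pi_S(Y),\dd\Pi_S(Y')]\,J\ .
\]
In particular $\Vert[\theta(Y),\theta(Y')]\Vert\leq8\,\Vert\dd\Pi_S(Y)\Vert\,\Vert\dd\Pi_S(Y')\Vert$.
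\end{proposition}

\begin{proof}
Write $\Pi=\Pi_S(x)$ and $\Pi^\perp=\Id-\Pi$. We have $J^tJ=\Id$ and $JJ^t=\Pi$. The vector $Y$ is tangent to a path $s\mapsto Ve^{2s\xi}V^t$, where $\xi$ is a diagonal $N\times N$ matrix. Along this path $\Pi_S$ equals $e^{s\xi}V^t(Ve^{2s\xi}V^t)^{-1}Ve^{s\xi}$. Differentiating at $s=0$ gives
\begin{equation}\label{eq:Diff}
\theta(Y)=2J^t\xi J\ ,\qquad \dd\Pi_S(Y)=\Pi^\perp\xi\,\Pi+\Pi\,\xi\,\Pi^\perp\ .
\end{equation}
Let $\xi'$ correspond to $Y'$. Since $\xi$ and $\xi'$ commute,
\[
[\theta(Y),\theta(Y')]=4J^t(\xi\Pi\xi'-\xi'\Pi\xi)J=-4J^t(\xi\Pi^\perp\xi'-\xi'\Pi^\perp\xi)J\ .
\]
Finally $\Pi J=J$, so that $J^t\,\dd\Pi_S(Y)\,\dd\Pi_S(Y')\,J=J^t\xi\Pi^\perp\xi'J$. This proves the equation. The inequality follows because $J$ is an isometric embedding.
\end{proof}

\begin{rmk}
By \eqref{eq:Diff}, $\dd\Pi_S(Y)$ vanishes exactly when $\xi$ preserves the row space of $V$. In that case $Ve^{s\xi}=g_sV$ for a diagonalisable one-parameter subgroup $g_s$ of $\GL(n,\R)$, which preserves $S$. These flat directions play the role that Barbot surfaces play in \cite{LT}.
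\end{rmk}

\subsection{Counting preimages}

We use two results on the sets which are definable in the ordered field of real numbers with the exponential function. This structure is o-minimal, by Wilkie's theorem \cite{Wilkie}. In an o-minimal structure, the fibres of a definable subset of $\R^k\times\R^l$ over the points of $\R^k$ have a uniformly bounded number of connected components \cite[Chapter 3]{vdD}.

A \emph{coordinate projection} is a map from $\Sym_N$ to $\R^m$ given by $m$ of the $N^2$ entries.

\begin{lemma}\label{lem:Count}
There is an integer $N_1$, depending only on $n$ and $m$, such that for every geodesic $m$-simplex $\sigma$, simplicial cone $S$, coordinate projection $p$ and point $y$ in $\R^m$, the set
\[
\big\{u\in(0,1)^m\mid \sigma(u)\in S\ ,\ p\big(\Pi_S(\sigma(u))\big)=y\big\}
\]
has at most $N_1$ connected components.
\end{lemma}

\begin{proof}
There are finitely many choices for $N$ and $p$, so we fix them. The map $(x,u)\mapsto x^u$ on $\Pos_n\times\R$ is definable. Indeed $z=x^u$ if and only if there are an orthogonal matrix $k$ and real numbers $r_i$ such that
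\[
x=k\operatorname{diag}(e^{r_i})\,k^t\qquad\hbox{and}\qquad z=k\operatorname{diag}(e^{ur_i})\,k^t\ .
\]
Hence $\sigma[x_0,\ldots,x_m](u)$ is a definable function of $(x_0,\ldots,x_m,u)$. The condition that $v$ generates a simplicial cone $S$, the condition $x\in S$ and the function $\Pi_S(x)$ are semialgebraic in $(v,x)$. The sets in the statement are therefore fibres of a single definable set, the parameters being $(x_0,\ldots,x_m,v,y)$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:Dom}}

Let $S$ be one of the cones given by the Covering Theorem, and let $E$ be the Borel set $\sigma^{-1}(S)\cap(0,1)^m$. Choose a linear projection $q$ from $\Sym_n$ onto the span of $S$. The map
\[
F:=\Pi_S\circ q\circ\sigma
\]
is defined and smooth on an open set containing $E$. On $E$, we define $h$ by $\vert a\vert_h:=\Vert\dd F(a)\Vert$.

The smooth map $\sigma-q\circ\sigma$ vanishes on $E$, so its differential vanishes almost everywhere on $E$. At such a point, $\dd\sigma$ takes values in the tangent space of $S$, and $\dd F=\dd\Pi_S\circ\dd\sigma$. Inequality \eqref{eq:Dom} then follows from Proposition \ref{pro:Gauss}.

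By the Cauchy--Binet formula, $\sqrt{\det h}\leq\sum_p\vert\det\dd(p\circ F)\vert$, where $p$ runs over the coordinate projections. Let $E_p$ be the subset of $E$ on which $\det\dd(p\circ F)$ is nonzero. Each point of $E_p$ is isolated in its fibre under $p\circ F$. By Lemma \ref{lem:Count}, a fibre thus contains at most $N_1$ points of $E_p$. As $p\circ F$ takes values in $[-1,1]^m$, the area formula gives
\[
\int_E\vert\det\dd(p\circ F)\vert\,\dd u=\int_{[-1,1]^m}\#\big(E_p\cap(p\circ F)^{-1}(y)\big)\,\dd y\leq2^mN_1\ .
\]
So $\int_E\sqrt{\det h}\,\dd u$ is bounded in terms of $n$ and $m$.

The open cube is covered by at most $N_0$ such sets $E$. We order them, and use at each point the form $h$ of the first set containing it.\qed

\section{Curvature inequalities}\label{s:Curvature}

This section contains two pointwise inequalities. The first concerns invariant forms.

\begin{definition}{\sc[Controlled form]}
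An alternating $m$-form $\omega$ on $\p$, with real or complex values, is \emph{controlled} if it is bounded on the set of tuples $(T_1,\ldots,T_m)$ such that $\Vert[T_i,T_j]\Vert\leq1$ for all $i$ and $j$.
\end{definition}

No bound is imposed on the vectors $T_i$ themselves.

\begin{theorem}\label{theo:Controlled}{\sc[Forms and curvature]}
Every $\kk$-invariant alternating form of positive degree on $\p$ is controlled.
\end{theorem}

The second concerns the volume element.

\begin{theorem}\label{theo:Matching}{\sc[Volume and curvature]}
If $m>\srk(X)$, there is a positive constant $c$ such that every orthonormal family $(T_1,\ldots,T_m)$ in $\p$ satisfies
\[
\max_{\pi\in\mathfrak S_m}\ \prod_{i=1}^m\big\Vert[T_i,T_{\pi(i)}]\big\Vert\geq c\ .
\]
\end{theorem}

\subsection{Trace forms}

For square matrices $T_1,\ldots,T_m$ of the same size, let
\[
s_m(T_1,\ldots,T_m):=\sum_{\pi\in\mathfrak S_m}\sgn(\pi)\,T_{\pi(1)}\cdots T_{\pi(m)}\ ,\qquad b_m:=\tr s_m\ .
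\]
In even degree, grouping the factors in pairs gives
\begin{equation}\label{eq:Even}
s_{2l}(T_1,\ldots,T_{2l})=2^{-l}\sum_{\pi}\sgn(\pi)\,[T_{\pi(1)},T_{\pi(2)}]\cdots[T_{\pi(2l-1)},T_{\pi(2l)}]\ .
\end{equation}
A cyclic permutation of $m$ letters preserves the trace and has sign $(-1)^{m-1}$. Hence $b_{2l}=0$ for $l\geq1$, while for odd $m\geq3$
\begin{equation}\label{eq:Odd}
b_m(T_1,\ldots,T_m)=m\,\tr\big(T_1\,s_{m-1}(T_2,\ldots,T_m)\big)\ .
\end{equation}

\begin{proposition}\label{pro:Trace}
Let $m\geq3$ be odd and let $r\geq1$. Then $b_m$ is bounded on the set of tuples of Hermitian $r\times r$ matrices such that $\Vert[T_i,T_j]\Vert\leq1$ for all $i$ and $j$.
\end{proposition}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $m$ and $r$. Equations \eqref{eq:Even} and \eqref{eq:Odd} have two consequences.
\begin{itemize}
\item[(a)] If one argument of $b_m$ is bounded, and the commutators of the others are bounded, then the value of $b_m$ is bounded.
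\item[(b)] If one argument is $\Id$, then $b_m$ vanishes, because $b_{m-1}=0$.
\end{itemize}
We argue by induction on $r$. The case $r=1$ follows from (b). In general, (b) allows us to assume that every $T_j$ has trace zero, and (a) allows us to assume that $\Vert T_1\Vert>1$.

Then $T_1$ has an eigenvalue of modulus at least $r^{-1/2}$ and another one of the opposite sign. So two consecutive eigenvalues differ by at least $r^{-3/2}$. Let $\C^r=E'\oplus E''$ be the orthogonal decomposition given by the eigenspaces on the two sides of this gap. Write $T_j=D_j+O_j$, where $D_j$ is block diagonal and $O_j$ is block off-diagonal. In an orthonormal eigenbasis of $T_1$, with eigenvalues $\lambda_a$, the entries of $[T_1,T_j]$ are $(\lambda_a-\lambda_b)(T_j)_{ab}$. Therefore
\[
\Vert O_j\Vert\leq r^{3/2}\ .
\]
The diagonal and off-diagonal parts of $[T_i,T_j]$ are respectively
\[
[D_i,D_j]+[O_i,O_j]\qquad\hbox{and}\qquad[D_i,O_j]+[O_i,D_j]\ .
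\]
Both are bounded, and so is $[O_i,O_j]$. It follows that the matrices $T_j(s):=D_j+sO_j$ have bounded commutators for $0\leq s\leq1$. By (a), the derivative
\[
\frac{\dd}{\dd s}\,b_m\big(T_1(s),\ldots,T_m(s)\big)=\sum_{j=1}^m b_m\big(T_1(s),\ldots,O_j,\ldots,T_m(s)\big)
\]
is bounded. It remains to bound $b_m(D_1,\ldots,D_m)$. This number is the sum of the values of $b_m$ on the two blocks. The blocks have size less than $r$ and bounded commutators, so the induction hypothesis applies after rescaling.
\end{proof}

\subsection{Proof of Theorem \ref{theo:Controlled}}

Linear combinations and exterior products of controlled forms are controlled. By Proposition \ref{pro:Generators}, it is enough to treat characteristic forms and trace forms. A characteristic form is a polynomial in the commutators $[T_i,T_j]$, hence is controlled. A trace form is $b_m(\rho(T_1),\ldots,\rho(T_m))$, where $m\geq3$ is odd and $\rho$ is a representation of $\g$ sending $\p$ to Hermitian matrices. Since $[\rho(T_i),\rho(T_j)]=\rho([T_i,T_j])$, it is controlled by Proposition \ref{pro:Trace}.\qed

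\subsection{Centralisers and the splitting rank}\label{ss:srk}

For a subset $A$ of $\p$, let $\z(A)$ be its centraliser in $\p$. If $H$ is nonzero, then $\exp\z(H)$ is the union of the geodesics parallel to $\exp(\R H)$, and is a totally geodesic product $\R\times Y$. Conversely, the tangent space of such a product centralises the direction of its factor $\R$. Thus
\[
\srk(X)=\max\{\dim\z(H)\mid H\in\p,\ H\neq0\}\ .
\]

\begin{lemma}\label{lem:Centraliser}
If $\mathfrak a$ is an abelian subspace of $\p$ of dimension $k\geq1$, then
\[
\dim\z(\mathfrak a)\leq\srk(X)+1-k\ .
\]
\end{lemma}

\begin{proof}
Let $\mathfrak a_0$ be a maximal abelian subspace of $\p$ containing $\mathfrak a$, and let $\p=\mathfrak a_0\oplus\bigoplus_{\alpha>0}\p_\alpha$ be the restricted root decomposition. Then $\z(\mathfrak a)$ is the sum of $\mathfrak a_0$ and of the spaces $\p_\alpha$ for which $\alpha$ vanishes on $\mathfrak a$. These roots span a subspace $L$ of codimension at least $k$ in $\mathfrak a_0^*$. Since the roots span $\mathfrak a_0^*$, there are positive roots $\alpha_1,\ldots,\alpha_{k-1}$ which are independent modulo $L$. Some nonzero $H$ in $\mathfrak a_0$ is killed by $L$ and by all the $\alpha_i$. Then $\z(H)$ contains $\z(\mathfrak a)\oplus\p_{\alpha_1}\oplus\cdots\oplus\p_{\alpha_{k-1}}$.
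\end{proof}

\subsection{Proof of Theorem \ref{theo:Matching}}

As in the Jacobian estimates of \cite{CF,LW}, we use a matching argument. The left hand side of the inequality is a continuous function on the compact space of orthonormal families, so it suffices to show that it never vanishes.

Suppose that it vanishes at $(T_1,\ldots,T_m)$. By the Frobenius--K\"onig theorem, which is a form of Hall's marriage theorem, there are subsets $I$ and $I'$ of $\{1,\ldots,m\}$ with $\#I+\#I'=m+1$, such that $[T_i,T_j]=0$ for all $i$ in $I$ and $j$ in $I'$. Let $k:=\#(I\cap I')\geq1$. The vectors indexed by $I\cap I'$ span an abelian subspace of dimension $k$. Its centraliser contains the $m+1-k$ independent vectors indexed by $I\cup I'$. Lemma \ref{lem:Centraliser} gives $m\leq\srk(X)$, a contradiction.\qed

\section{Boundedness Theorems}\label{s:Proofs}

We now integrate the inequalities of Section \ref{s:Curvature}. Given a geodesic $m$-simplex $\sigma$ of $X$, with $m\geq1$, we denote by $h$ the field provided by Theorem \ref{theo:Dom}.

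\subsection{Proof of Theorems \ref{theo:Dupont} and \ref{theo:Comparison}}

Degree zero is trivial. Consider a point at which \eqref{eq:Dom} holds, and a Euclidean orthonormal basis $(e_1,\ldots,e_m)$ of $\R^m$ which is orthogonal for $h$. For $\varepsilon>0$, the vectors
\[
T_j:=\frac{\theta(\dd\sigma(e_j))}{\sqrt8\,(\vert e_j\vert_h+\varepsilon)}
\]
belong to $\p$ and satisfy $\Vert[T_i,T_j]\Vert\leq1$. By Theorem \ref{theo:Controlled}, $\vert\omega(T_1,\ldots,T_m)\vert$ is at most a constant $C_\omega$ depending only on $\omega$. Letting $\varepsilon$ tend to zero, we obtain
\[
\vert\sigma^*\omega(e_1,\ldots,e_m)\vert\leq8^{m/2}C_\omega\prod_{j=1}^m\vert e_j\vert_h=8^{m/2}C_\omega\sqrt{\det h}\ .
\]
Hence $\int\vert\sigma^*\omega\vert\leq8^{m/2}C_\omega C_0$, which is Theorem \ref{theo:Dupont}.

By \cite{Du76}, every class in $H^m_c(\G,\R)$ is represented by a cocycle $c_\omega$. We have just shown that this cocycle is bounded, and Theorem \ref{theo:Comparison} follows.\qed

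\subsection{Proof of Theorem \ref{theo:Volume}}

Let $g$ be the metric of $X$, and assume first that $m>\srk(X)$. Consider a point at which \eqref{eq:Dom} holds and $\sigma$ is an immersion. Choose a basis $(e_1,\ldots,e_m)$ which is orthonormal for $\sigma^*g$ and orthogonal for $h$. Theorem \ref{theo:Matching} and inequality \eqref{eq:Dom} give
\[
c\leq8^m\prod_{j=1}^m\vert e_j\vert_h^2=8^m\,\frac{\det h}{\det\sigma^*g}\ .
\]
The points where $\sigma$ is not an immersion do not contribute to the volume. So the volume of $\sigma$, counted with multiplicity, is at most $8^{m/2}c^{-1/2}C_0$.

Assume now that $m\leq\srk(X)$. Take a totally geodesic product $\R\times Y$ of dimension $\srk(X)$, and let $\tau$ be its first coordinate. It contains a geodesic $m$-simplex $\sigma$ which, on some open set, is an immersion with $\dd(\tau\circ\sigma)\neq0$. Indeed, in normal coordinates and after rescaling, small geodesic simplices converge smoothly to affine ones. The map $(\tau,y)\mapsto(L\tau,y)$ preserves affinely parametrised geodesics, so it sends $\sigma$ to a geodesic simplex. On the open set above, it multiplies the volume element by
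\[
\big(1+(L^2-1)\,\vert\dd(\tau\circ\sigma)\vert_{\sigma^*g}^2\big)^{1/2}\ ,
\]
which tends to infinity with $L$.\qed

\section{Convex projective domains}\label{s:Convex}

In this last section $\Pos_n$ is replaced by an arbitrary convex cone. Compactness now comes from a theorem of Benz\'ecri, and the degenerate objects are the decomposable cones.

\subsection{Pointed convex cones}

Let $E$ be a real vector space of dimension $d+1$, with a Lebesgue measure $\Leb$. An open convex cone $C$ in $E$ is \emph{proper} if its closure contains no line. We write $x\leq y$ when $y-x$ lies in $\overline C$. Cones carry the Hausdorff topology of the traces of their closures on a ball, and a \emph{limit} of $C$ is a proper cone in the closure of its $\GL(E)$-orbit.

\begin{theorem}\label{theo:Benzecri}{\sc[Benz\'ecri \cite{Benzecri}]}
The group $\GL(E)$ acts properly and cocompactly on the space of pairs $(x,C)$, where $C$ is a proper cone and $x$ is a point of $C$.
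\end{theorem}

Such a pair defines a norm $\Vert\cdot\Vert_x$ on $E$, with unit ball
\[
B_x:=\{w\in E\mid -x\leq w\leq x\}\ .
\]
This norm depends continuously on $(x,C)$. We have $B_{\lambda x}=\lambda B_x$, and $B_x\subset B_y$ whenever $x\leq y$.

The measure $\dd x/\Leb(B_x)$ on $C$ is invariant under homotheties, so it induces a measure on the projectivisation $\Omega$ of $C$. We use this measure as our volume. By Theorem \ref{theo:Benzecri}, it agrees with the Busemann volume of the Hilbert metric up to factors bounded in terms of $d$.

\subsection{A gap lemma}

For a subspace $W$ of $E$, let $\Vert\cdot\Vert_{x,W}$ be the quotient norm of $\Vert\cdot\Vert_x$ on $E/W$.

\begin{lemma}\label{lem:Gap}{\sc[Gap Lemma]}
Assume that no limit of $C$ is decomposable, and let $A\geq1$. Then there is $\mu>1$ with the following property. Let $W$ be a subspace different from $0$ and $E$, let $x$ be in $C$, let $b$ be in $W$ with $0\leq b\leq x$, and put $y:=x+(\mu-1)b$. Then one of the following inequalities fails:
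\begin{equation}\label{eq:Gap}
\mu\Vert\cdot\Vert_y\leq A\Vert\cdot\Vert_x\ \hbox{ on }W\ ,\qquad
\Vert\cdot\Vert_{x,W}\leq A\Vert\cdot\Vert_{y,W}\ \hbox{ on }E/W\ .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that both hold for a sequence $(\mu_k,W_k,x_k,b_k,y_k)$ with $\mu_k$ tending to infinity. By Theorem \ref{theo:Benzecri}, after applying linear maps and extracting, the pointed cones $(x_k,C_k)$ converge to $(x,C_\infty)$, where $C_\infty$ is a limit of $C$. Since $\Vert b_k\Vert_{x_k}\leq1$, we may also assume that $W_k$ converges to a subspace $W$, and $b_k$ to a vector $b$ of $F:=\overline{C_\infty}\cap W$.

\medskip
\noindent{\sc First step:} \emph{$b$ lies in the interior $F^\circ$ of $F$ in $W$.}

If $w$ is in $W_k$ and $\Vert w\Vert_{x_k}\leq1/A$, the first inequality shows that $y_k/\mu_k+w$ lies in $\overline{C_k}$. Since $y_k/\mu_k$ converges to $b$, we obtain $b+w\in F$ for all $w$ in $W$ with $\Vert w\Vert_x<1/A$.

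\medskip
\noindent{\sc Second step:} \emph{the image $C'$ of $C_\infty$ in $E/W$ is proper.}

For fixed $\lambda\geq0$ and large $k$ we have $x_k+\lambda b_k\leq y_k$. In the limit, the second inequality therefore gives
\begin{equation}\label{eq:Quot}
\Vert e\Vert_{x,W}\leq A\Vert e\Vert_{x+\lambda b}\qquad\hbox{for all $e$ in $E$ and $\lambda\geq0$.}
\end{equation}
If $C'$ is not proper, it contains the image of a line $x+\R e$ with $e$ not in $W$. For each $r>0$ there are then $w_+$ and $w_-$ in $W$ such that $x\pm re+w_\pm$ lies in $C_\infty$. By the first step, $\lambda b-w_\pm$ lies in $F$ for large $\lambda$. So $x+\lambda b\pm re$ lies in $C_\infty$, and $\Vert e\Vert_{x+\lambda b}\leq1/r$. For large $r$ this contradicts \eqref{eq:Quot}.

\medskip
\noindent{\sc Third step:} \emph{$C'\times F^\circ$ is a limit of $C_\infty$.}

Choose a complement of $W$ to identify $E$ with $(E/W)\times W$, and let $g_\lambda(e,w):=(e,w/\lambda)$. Given $(e,w)$ in $C'\times F^\circ$, pick $w_0$ with $(e,w_0)$ in $C_\infty$. For large $\lambda$, the vector $(e,\lambda w)=(e,w_0)+(0,\lambda w-w_0)$ lies in $C_\infty$, so $(e,w)$ lies in $g_\lambda C_\infty$. Conversely, let points $(e_\lambda,w_\lambda)$ of $g_\lambda\overline{C_\infty}$ converge to $(e,w)$ along a sequence of $\lambda$ tending to infinity. Then $e$ is in $\overline{C'}$. Moreover $(e_\lambda/\lambda,w_\lambda)$ is in $\overline{C_\infty}$, so $w$ is in $F$. Thus $g_\lambda C_\infty$ converges to $C'\times F^\circ$.

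This product is proper and is a limit of $C$, contrary to our assumption.
\end{proof}

\subsection{The thick part of a simplex}

Let $(v_0,\ldots,v_d)$ be a basis of $E$ contained in $\overline C$, with dual basis $(v_0^*,\ldots,v_d^*)$. For $t$ in $(0,\infty)^{d+1}$, put
\[
x(t):=\sum_{i=0}^d t_iv_i\in C\ ,\qquad \kappa(t):=\max_i\ \max_{w\in B_{x(t)}}\frac{\vert v_i^*(w)\vert}{t_i}\ .
\]
The ball $B_{x(t)}$ contains the vectors $t_iv_i$, so $\kappa\geq1$. The function $\kappa$ is invariant under scaling. We view it as a function on $\R^d$ through the coordinates $\log(t_i/t_0)$, and equip $\R^d$ with the supremum norm.

\begin{proposition}\label{pro:Thick}
If no limit of $C$ is decomposable, there is a constant $L$, independent of the basis, such that for every $R\geq1$ the set $\{\kappa\leq R\}$ has diameter at most $L\log(2R)$.
\end{proposition}

\begin{proof}
Let $\kappa(t)$ and $\kappa(t')$ be at most $R$. For $\lambda>0$, define $t^\lambda_i:=\min(\lambda t_i,t'_i)$. Then $B_{x(t^\lambda)}$ is contained in $\lambda B_{x(t)}\cap B_{x(t')}$, and therefore $\kappa(t^\lambda)\leq R$.

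Up to scaling, $t^\lambda$ moves from $t$ to $t'$ along at most $d$ segments. On each of them, $\lambda$ runs over an interval $[\lambda_0,\lambda_1]$, and
\[
x(t^\lambda)=a+\lambda b\ ,\qquad a=\sum_{i\in I}t'_iv_i\ ,\qquad b=\sum_{j\notin I}t_jv_j\ ,
\]
for some nonempty proper subset $I$ of the indices. It suffices to bound $\log(\lambda_1/\lambda_0)$ by a constant times $\log(2R)$.

Let $W$ be the span of the $v_j$ for $j$ not in $I$, and consider the norms
\[
P_\lambda:=\lambda\Vert\cdot\Vert_{a+\lambda b}=\Vert\cdot\Vert_{a/\lambda+b}\ \hbox{ on }W\ ,\qquad Q_\lambda:=\Vert\cdot\Vert_{a+\lambda b,W}\ \hbox{ on }E/W\ .
\]
The first is nondecreasing in $\lambda$ and the second is nonincreasing. In the fixed bases $(t_jv_j)_{j\notin I}$ and $(t'_iv_i)_{i\in I}$, both lie between $R^{-1}\Vert\cdot\Vert_{\ell^\infty}$ and $\Vert\cdot\Vert_{\ell^1}$. Consequently
\[
f(\lambda):=\log_2\Leb\{Q_\lambda\leq1\}-\log_2\Leb\{P_\lambda\leq1\}
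\]
is a sum of two nondecreasing functions, and
\[
f(\lambda_1)-f(\lambda_0)\leq D:=\log_2\big((d+1)!\,R^{d+1}\big)\ .
\]

There is a constant $A$, depending only on $d$, such that if $B\subset B'$ are symmetric convex bodies of dimension at most $d$ whose volumes have ratio at most $2$, then $B'\subset AB$. Let $\mu$ be given by the Gap Lemma for this constant. Suppose that $f$ increases by at most $1$ on a subinterval $[\lambda,\mu\lambda]$. Then $P_{\mu\lambda}\leq AP_\lambda$ and $Q_\lambda\leq AQ_{\mu\lambda}$. These are the inequalities \eqref{eq:Gap} for the point $a+\lambda b$ and the vector $\lambda b$, which is impossible. So $f$ increases by more than $1$ on each such subinterval, and $\log(\lambda_1/\lambda_0)\leq(D+1)\log\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:Hilbert}}

In the coordinates $\log(t_i/t_0)$, the volume of the simplex spanned by $(v_0,\ldots,v_d)$ is the integral over $\R^d$ of
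\[
\delta(t):=\frac{\vert\det(t_0v_0,\ldots,t_dv_d)\vert}{\Leb(B_{x(t)})}\ .
\]
Let $i$ and $w$ realise $\kappa(t)$. The ball $B_{x(t)}$ contains the convex hull of $\pm w$ and of the vectors $\pm t_jv_j$ for $j\neq i$. Hence $\delta\leq(d+1)!/\kappa$. If no limit of $C$ is decomposable, Proposition \ref{pro:Thick} gives
\[
\int_{\R^d}\delta\leq(d+1)!\sum_{j\geq0}2^{-j}\Leb\{\kappa\leq2^{j+1}\}\leq(d+1)!\sum_{j\geq0}2^{-j}\big(L(j+2)\big)^d\ ,
\]
which is finite and independent of the simplex.

Conversely, let $g_kC$ converge to a proper cone $C'\times C''$. Choose bases of the two factors inside $C'$ and $C''$. Together they span an open simplex in the projectivisation of $C'\times C''$. The positive function $\delta$ of this simplex is invariant under the homotheties of one factor, so the simplex has infinite volume. It therefore contains compact simplices of arbitrarily large volume. For large $k$, each of them lies in the projectivisation of $g_kC$, where its volume is close to its volume in the limit.\qed

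\subsection{Proof of Theorem \ref{theo:SV}}

Let $M=\Gamma\backslash\Omega$, which we may assume oriented. We lift $\Gamma$ to a group of automorphisms of $C$ of determinant $\pm1$.

Assume that $C$ is not decomposable. The group generated by $\Gamma$ and the homotheties acts cocompactly on $C$. By the properness in Theorem \ref{theo:Benzecri}, every limit of $C$ is then linearly isomorphic to $C$. So Theorem \ref{theo:Hilbert} applies, and we conclude by the straightening argument of Thurston and Gromov \cite{Gromov}. Lift each point of $\Omega$ to the unique $x$ in $C$ with $\Leb(B_x)=1$. Replace each singular simplex of $\Omega$ by the projection of the affine simplex spanned by the lifts of its vertices. This operation commutes with $\Gamma$ and with faces, and by convexity it is equivariantly chain homotopic to the identity. By Theorem \ref{theo:Hilbert}, the integrals of a volume form $\nu$ of $M$ over straight $d$-simplices are bounded in absolute value by some constant $c$. Hence $0<\int_M\nu\leq c\Vert M\Vert$.

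Assume now that $C$ is decomposable. Every extreme ray of a product lies in one of the factors, so the decomposition of $C$ into indecomposable factors is unique up to order. A subgroup of finite index of $\Gamma$ thus preserves each factor. The homotheties of one factor descend to a nontrivial flow on the corresponding finite cover $M'$. The automorphism group of $\Omega$ acts properly, so it preserves a Riemannian metric, for which this flow is isometric. The compact isometry group of $M'$ then has positive dimension and contains a circle. A closed manifold with a nontrivial smooth circle action has zero simplicial volume \cite{Yano}. Hence $\Vert M'\Vert=0$ and $\Vert M\Vert=0$.\qed

\appendix

\section{Generators for invariant forms}

We recall the classical description of the algebra $\mathcal A$ of complex valued $\kk$-invariant alternating forms on $\p$.

\subsection{The compact dual}

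Let $\U$ be the simply connected compact group with Lie algebra $\kk\oplus i\p$, let $\iota$ be its involution, and let $\K'$ be the connected subgroup with Lie algebra $\kk$. Each cohomology class of the symmetric space $\U/\K'$ contains a unique invariant form, so that $\mathcal A=H^*(\U/\K',\C)$. Let $p$ be the principal $\K'$-bundle $\U\to\U/\K'$. We consider two kinds of elements of $\mathcal A$.
\begin{enumerate}
\item A \emph{characteristic form} is the antisymmetrisation of $f([T_1,T_2],\ldots,[T_{2l-1},T_{2l}])$, where $l\geq1$ and $f$ is an invariant symmetric $l$-linear form on $\kk$. These are the Chern--Weil forms of $p$ for its canonical connection.
\item A \emph{trace form} is $b_m(\rho(T_1),\ldots,\rho(T_m))$, where $m\geq3$ is odd and $\rho$ is the complexified differential of a unitary representation of $\U$. The matrices $\rho(T)$, for $T$ in $\p$, are Hermitian.
\end{enumerate}

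The following results are in \cite{Cartan} and \cite[Chapters VI, X and XI]{GHV}. The third says that symmetric pairs are Cartan pairs.

\begin{theorem}\label{theo:Cartan}{\sc[Cartan, Chevalley, Samelson]}
\begin{enumerate}
\item The primitive classes of $H^*(\U,\C)$ are spanned by the bi-invariant forms obtained by antisymmetrising $f(T_0,[T_1,T_2],\ldots,[T_{2l-1},T_{2l}])$, where $f$ is an invariant symmetric form on the Lie algebra of $\U$.
\item The image of $p^*$ in $H^*(\U,\C)$ is generated, as an algebra, by the primitive classes that it contains.
\item The kernel of $p^*$ is the ideal generated by the characteristic forms.
\end{enumerate}
\end{theorem}

The invariant polynomials on a complex semisimple Lie algebra are spanned by the functions $T\mapsto\tr(\rho(T)^k)$, where $\rho$ is a finite dimensional representation \cite[\S23.1]{Humphreys}. Those of degree one vanish. By the first item, the primitive classes of $\U$ are therefore spanned by the bi-invariant forms whose value at the identity is $b_m\circ\rho$, with $m\geq3$ odd.

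\subsection{Generators}

\begin{proposition}\label{pro:Generators}{\sc[Generators]}
The unital algebra $\mathcal A$ is generated by the characteristic forms and the trace forms.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the subalgebra that they generate. Consider the map $\varphi$ from $\U/\K'$ to $\U$ given by $\varphi(g\K')=g\,\iota(g)^{-1}$. It pulls back bi-invariant forms to invariant forms, and its differential at the base point is twice the inclusion of $i\p$. So $\varphi^*z$ belongs to $\mathcal B$ for every primitive class $z$. Since $z$ is primitive, we also have $p^*\varphi^*z=z-\iota^*z$.

Suppose moreover that $z=p^*y$, where $y$ has the same odd degree as $z$. The involution $\iota$ induces on $\U/\K'$ the symmetry at the base point, which acts by $-1$ on invariant forms of odd degree. Hence $\iota^*z=-z$ and $p^*\varphi^*z=2z$. By the second item of Theorem \ref{theo:Cartan}, it follows that $p^*\mathcal B=p^*\mathcal A$.

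By the third item, every homogeneous element of $\mathcal A$ is then the sum of an element of $\mathcal B$ and of products of characteristic forms with elements of lower degree. Induction on the degree gives $\mathcal A=\mathcal B$.
\end{proof}

\begin{thebibliography}{GHV76}

\bibitem[Ben03]{Be03} Y.~Benoist, \emph{Convexes hyperboliques et fonctions quasisym\'etriques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{97} (2003).

\bibitem[Ben04]{Be04} Y.~Benoist, \emph{Convexes divisibles I}, in Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004.

\bibitem[Bz60]{Benzecri} J.-P.~Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France \textbf{88} (1960).

\bibitem[Bro21]{Brown} F.~Brown, \emph{Invariant differential forms on complexes of graphs and Feynman integrals}, SIGMA \textbf{17} (2021).

\bibitem[Buc07a]{Bu1} M.~Bucher-Karlsson, \emph{Finiteness properties of characteristic classes of flat bundles}, Enseign. Math. \textbf{53} (2007).

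\bibitem[Buc07b]{Bu2} M.~Bucher-Karlsson, \emph{Simplicial volume of locally symmetric spaces covered by $\mathrm{SL}_3\R/\mathrm{SO}(3)$}, Geom. Dedicata \textbf{125} (2007).

\bibitem[BBI18]{BBI} M.~Bucher, M.~Burger and A.~Iozzi, \emph{The bounded Borel class and $3$-manifold groups}, Duke Math. J. \textbf{167} (2018).

\bibitem[Car50]{Cartan} H.~Cartan, \emph{La transgression dans un groupe de Lie et dans un espace fibr\'e principal}, Colloque de topologie, Bruxelles, 1950.

\bibitem[CVV08]{CVV} B.~Colbois, C.~Vernicos and P.~Verovic, \emph{Area of ideal triangles and Gromov hyperbolicity in Hilbert geometry}, Illinois J. Math. \textbf{52} (2008).

\bibitem[CF03]{CF} C.~Connell and B.~Farb, \emph{The degree theorem in higher rank}, J. Differential Geom. \textbf{65} (2003).

\bibitem[vdD98]{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

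\bibitem[Dup76]{Du76} J.~L.~Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology \textbf{15} (1976).

\bibitem[Dup79]{Du79} J.~L.~Dupont, \emph{Bounds for characteristic numbers of flat bundles}, in Algebraic topology, Aarhus 1978, Lecture Notes in Math. \textbf{763}, Springer, 1979.

\bibitem[GM82]{GM} I.~M.~Gelfand and R.~D.~MacPherson, \emph{Geometry in Grassmannians and a generalization of the dilogarithm}, Adv. Math. \textbf{44} (1982).

\bibitem[Gon05]{Goncharov} A.~B.~Goncharov, \emph{Polylogarithms, regulators, and Arakelov motivic complexes}, J. Amer. Math. Soc. \textbf{18} (2005).

\bibitem[GHV76]{GHV} W.~Greub, S.~Halperin and R.~Vanstone, \emph{Connections, curvature, and cohomology}, Vol.~III, Academic Press, 1976.

\bibitem[Gro82]{Gromov} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{56} (1982).

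\bibitem[Ham00]{Hamida} N.~Hamida, \emph{Description explicite du r\'egulateur de Borel}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000).

\bibitem[HO12]{HO} T.~Hartnick and A.~Ott, \emph{Surjectivity of the comparison map in bounded cohomology for Hermitian Lie groups}, Int. Math. Res. Not. (2012).

\bibitem[Hum72]{Humphreys} J.~E.~Humphreys, \emph{Introduction to Lie algebras and representation theory}, Springer, 1972.

\bibitem[IY82]{IY} H.~Inoue and K.~Yano, \emph{The Gromov invariant of negatively curved manifolds}, Topology \textbf{21} (1982).

\bibitem[KK20]{KK} S.~Kim and I.~Kim, \emph{Simplicial volume, barycenter method, and bounded cohomology}, Math. Ann. \textbf{377} (2020).

\bibitem[KA80]{KA} F.~Kubo and T.~Ando, \emph{Means of positive linear operators}, Math. Ann. \textbf{246} (1980).

\bibitem[LT20]{LT} F.~Labourie and J.~Toulisse, \emph{Quasicircles and quasiperiodic surfaces in pseudo-hyperbolic spaces}, arXiv:2010.05704.

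\bibitem[LS06]{LS} J.-F.~Lafont and B.~Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. \textbf{197} (2006).

\bibitem[LW19]{LW} J.-F.~Lafont and S.~Wang, \emph{Barycentric straightening and bounded cohomology}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[Mon06]{Monod} N.~Monod, \emph{An invitation to bounded cohomology}, International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., 2006.

\bibitem[Sav82]{Savage} R.~P.~Savage, \emph{The space of positive definite matrices and Gromov's invariant}, Trans. Amer. Math. Soc. \textbf{274} (1982).

\bibitem[Wan20]{Wang} S.~Wang, \emph{On splitting rank of non-compact type symmetric spaces and bounded cohomology}, J. Topol. Anal. \textbf{12} (2020).

\bibitem[Wil96]{Wilkie} A.~J.~Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996).

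\bibitem[Yan82]{Yano} K.~Yano, \emph{Gromov invariant and $S^1$-actions}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{29} (1982).

\end{thebibliography}

\end{document}
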